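\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\trianglerighteq}

\begin{document}

\title{The scaling limit and the maximum vertex degree\\ of random multitriangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the scaling limit of a uniformly random set of chords of a polygon in which no $k+1$ chords cross pairwise, and of a uniformly random maximal such set. Both converge to the same maximal family of chords of the circle, which is coded by $k$ non-colliding Brownian excursions and is Aldous's Brownian triangulation when $k=1$. We also determine the asymptotic law of the maximum vertex degree, and we show that flips mix in polynomial time, uniformly in $k$. In place of the dual tree, which exists only for $k=1$, we use a variational formula for the inverse of the RSK correspondence.
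\end{abstract}

\section{Introduction}

In this paper we describe large random dissections of a polygon in which a bounded amount of crossing is allowed. Label the point $e^{2\pi ij/n}$ by $j$, for $1\le j\le n$, and call a set of $r$ chords that cross pairwise inside the disc an \emph{$r$-crossing}. The \emph{length} of a chord is the cyclic distance between its labels. Chords of length at most $k$, which we call \emph{short}, belong to no $(k+1)$-crossing. A \emph{$k$-dissection} is a set of chords that contains the short chords and no $(k+1)$-crossing. The maximal ones are the \emph{$k$-triangulations}, or multitriangulations. For $n>2k$ they all have $k(2n-2k-1)$ chords \cite{CP,Nak,DKM}.

The case $k=1$ is well understood. Aldous \cite{Ald} showed that uniform triangulations converge to the Brownian triangulation, and Curien and Kortchemski \cite{CK} found the same limit for uniform dissections. The maximum degree was studied in \cite{DFHNS,GW} for triangulations and in \cite{BPS,DGN,CK} for dissections, where Rivera-Lopez and Rizzolo \cite{RR} showed that it is $\log_bn+\log_b\log_bn+O_{\prob}(1)$ with $b=1+\sqrt2$. This work rests on the tree structure of a dissection. For $k\ge2$ there is a large combinatorial literature, which includes exact enumeration \cite{Jon,Kra}, a decomposition into stars \cite{PS}, and the distribution of the degree of one vertex \cite{SS}. To our knowledge, neither the scaling limit nor the maximum degree was known for any $k\ge2$.

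We first construct the limit. Let
$$
\mathbb W=\{x\in\R^k:x_1>\dots>x_k>0\},\qquad h(x)=\prod_ix_i\prod_{i<j}(x_i^2-x_j^2),\qquad H_s(x)=h(x)e^{-\|x\|^2/2s}.
$$
Let $X=(X_1,\dots,X_k)$ consist of $k$ non-colliding Brownian excursions \cite{TW}. This is the continuous process on $[0,1]$ with $X(0)=X(1)=0$ whose law on each $[\eps,1-\eps]$ is that of a Brownian motion $B$, started from Lebesgue measure and weighted by a constant multiple of
\begin{equation}\label{weight}
H_\eps(B(\eps))\,H_\eps(B(1-\eps))\,\mathbf 1(B\text{ stays in }\mathbb W).
\end{equation}
A \emph{pattern} is an array of times $\tau=(\tau^m_i)_{1\le i\le m\le k}$ with $\tau^{m+1}_i\le\tau^m_i\le\tau^{m+1}_{i+1}$. With $X_{k+1}=0$, set
\begin{equation}\label{defM}
\M(s,t)=\min_\tau\ \sum_{m=1}^k\sum_{i=1}^m(X_m-X_{m+1})(\tau^m_i),
\end{equation}
where $\tau$ runs over the patterns with entries in $[s,t]$. For $k=1$ this is the minimum of an excursion on $[s,t]$. We will see that there is a measure $\m$ on $\{0\le x<y\le1\}$ with $\m([0,s]\times[t,1])=\M(s,t)$. We identify $(x,y)$ with the chord $[e^{2\pi ix},e^{2\pi iy}]$, and define the \emph{Brownian $k$-triangulation} $\mathbf B_k$ as the support of $\m$ together with the degenerate chords $(x,x)$. It is a closed subset of the compact space of all chords, and we use the Hausdorff topology for such sets.

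For $0<z<\infty$, let $D_n$ be a $k$-dissection chosen with probability proportional to $z^{\#\text{chords}}$, so that $z=1$ gives the uniform law. For $z=\infty$, let $D_n$ be a uniform $k$-triangulation. Put $q=\sqrt{z/(1+z)}\in(0,1]$.

\begin{theorem}\label{thmLimit}
Fix $k\ge1$ and $z\in(0,\infty]$. For $s\le t$, let $N_n(s,t)$ be the number of chords $ij\in D_n$ with $i\le sn$ and $j>tn$. Then
$$
\left(D_n,\ \frac{N_n}{(1+q)\sqrt{2qn}}\right)\longrightarrow(\mathbf B_k,\M)
$$
in distribution, with the uniform topology in the second coordinate. Almost surely, $\mathbf B_k$ has no $(k+1)$-crossing, and adding any chord to it creates one.
\end{theorem}

For example, the number of chords met by a line that cuts off a fraction $s$ of the vertices converges, after rescaling, to $\sum_iX_i(s)$. Here $X(s)$ has the law of the nonzero singular values of a Gaussian antisymmetric matrix of order $2k+1$, each counted once.

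\begin{theorem}\label{thmDegree}
Fix $k\ge1$ and $z\in(0,\infty]$, let $b=1+1/q$, and let $\Delta_n$ be the maximum vertex degree of $D_n$. Let $Y$ have the negative binomial law $\prob(Y=j)=\binom{j+2k-1}{j}(1+q)^{-2k}b^{-j}$. Then
$$
\sup_j\big|\prob(\Delta_n<2k+j)-e^{-n\prob(Y\ge j)}\big|\longrightarrow0.
$$
In particular, $\Delta_n=\log_bn+(2k-1)\log_b\log_bn+O_{\prob}(1)$.
\end{theorem}

Thus $b=1+\sqrt2$ for uniform $k$-dissections and $b=2$ for uniform $k$-triangulations. For $k=1$ we recover the centerings in \cite{RR} and \cite{GW}.

Our last result holds for all $k$ at once. Two $k$-triangulations are adjacent in the \emph{flip graph} if they differ in one chord. This graph is regular of degree $k(n-2k-1)$ \cite{Nak,DKM}. For $k=1$ its random walk mixes in polynomial time \cite{MRS}, and much sharper bounds than ours are available \cite{EF,AFST}. We know of no earlier polynomial bound for $k\ge2$.

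\begin{theorem}\label{thmFlips}
Let $k\ge1$ and $n\ge2k+2$. If a set $\mathcal S$ contains at most half of the $k$-triangulations, then at least $|\mathcal S|/(8k^3n)$ edges of the flip graph leave $\mathcal S$. Hence the lazy random walk on the flip graph mixes in $O(k^8n^6)$ steps.
\end{theorem}

We encode multigraphs by sequences of partitions, as in \cite{CDDSY,Kra}. The difficulty is that the positions of the chords are recovered from this encoding by a recursive algorithm. Our main tool is a closed formula for its output. A discrete version of \eqref{defM} counts the chords in a rectangle, and its minimizers give the size of the largest crossing among them. The formula is a relative of the last passage and Pitman transforms of \cite{OY,BBO}. For Theorem \ref{thmFlips} we combine it with an idea of Karzanov and Khachiyan \cite{KK}, who derived the expansion of a graph from isoperimetry in a polytope.

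Section 2 deduces Theorem \ref{thmLimit} from a coding lemma. The coding is constructed in Section 3, and the lemma is proved in Sections 4 and 5. Sections 6 and 7 contain the proofs of Theorems \ref{thmDegree} and \ref{thmFlips}.

\section{Multidissections}

Here we give multiplicities to the chords and reduce Theorem \ref{thmLimit} to a statement about paths.

\begin{defn}
A \emph{multidissection} is an array $w=(w_{ij})_{1\le i<j\le n}$ of non-negative integers whose support has no $(k+1)$-crossing. We write $W_v$ for the total multiplicity of the chords at $v$, and $M(s,t)=\sum_{i\le s,\,j>t}w_{ij}$ for integers $0\le s\le t\le n$.
\end{defn}

For $q<1$, choose $w$ with probability proportional to $\prod_vq^{W_v}$. Summing over multiplicities gives each chord of the support the weight $q^2/(1-q^2)=z$. We may therefore take $D_n$ to be the support of $w$ together with the short chords. Each short chord is in the support with probability $q^2$, independently of all other chords. Given the support, the multiplicities are independent geometric variables of mean $1/(1-q^2)$.

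To treat $z=\infty$ we use $z_n=2^{n^2}$ instead. This changes the law of $D_n$ by at most $2^{\binom n2}/z_n$ in total variation, and changes $n\prob(Y\ge j)$ by $o(1)$. So, until Section 7, we assume that $q=q_n<1$ converges to a positive limit. Constants $C$ do not depend on $q$ as long as it is bounded below. We put
$$
\kappa=\frac{\sqrt{2q}}{1-q},\qquad a_n=\kappa\sqrt n,\qquad |x|=x_1+\dots+x_k\quad(x\in\R^k).
$$

The \emph{cost} of a pattern in $[s,t]$ for a continuous path $f$ is the sum in \eqref{defM}, with $f$ in place of $X$. It has a useful second form. For $\sigma,\sigma'\in\{0,1\}^k$, write $\sigma\dom\sigma'$ if $\sigma_1+\dots+\sigma_m\ge\sigma'_1+\dots+\sigma'_m$ for all $m$. The formula
$$
\sigma_m(u)=\#\{i:\tau^m_i\ge u\}-\#\{i:\tau^{m-1}_i\ge u\}
$$
identifies patterns with the left-continuous step functions $\sigma:(s,t]\to\{0,1\}^k$ that are non-increasing for $\dom$. We call these \emph{selectors}. Summation by parts shows that the cost is
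\begin{equation}\label{selectorCost}
|f(s)|+\int_s^t\langle\sigma(u),df(u)\rangle.
\end{equation}

\begin{lemma}\label{coding}
One can attach to each multidissection a continuous path $f:[0,1]\to\R^k$ and a finite set $G\subset[0,1]$ containing $0,\frac1n,\dots,1$, with the following properties. For integers $0\le s\le t\le n$, call a pattern \emph{optimal for $(s,t)$} if it has the least cost among patterns with entries in $G\cap[s/n,t/n]$.
\begin{enumerate}
\item This least cost is $M(s,t)$.
\item Let $s\le u\le t$ and $1\le r\le k$ be integers. The chords $ij$ of the support with $s<i\le u$ and $j>t$ contain an $r$-crossing if and only if every optimal pattern for $(s,t)$ has $\tau^k_r<u/n$.
\item For the random multidissection, $f/a_n\to X$ in distribution, in the uniform topology.
\end{enumerate}
\end{lemma}

We also need two properties of the minimizers in \eqref{defM}.

\begin{lemma}\label{brownian}
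\begin{enumerate}
\item For fixed $0<s<t<1$, almost surely all minimizers on $[s,t]$ have the same top row $(\tau^k_1,\dots,\tau^k_k)$.
\item If $k\ge2$, then almost surely, for all $0<s<t<1$, every minimizer on $[s,t]$ has $\tau^k_2>s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The minimizers depend only on the increments of the path, so by \eqref{weight} we may replace $X$ by a Brownian motion $B$.

(i) Adding $\eps u^j$ to every coordinate of $B(u)$ adds $\eps\sum_i(\tau^k_i)^j$ to the cost. The minimum is concave in $\eps$, so for some fixed $\eps$ it is almost surely differentiable there. By the Cameron--Martin theorem, it is almost surely differentiable at $0$. Every minimizer then has $\sum_i(\tau^k_i)^j$ equal to the derivative. These sums, for $1\le j\le k$, determine the top row.

(ii) If $\tau^k_2=s$, the selector vanishes in two coordinates $p\ne p'$ on some interval $(s,s+\eps]$. Changing either coordinate to $1$ on $(s,u]$, for $u\le s+\eps$, gives another selector. By minimality, $B_p$ and $B_{p'}$ both attain their minimum over $[s,s+\eps]$ at $s$. Reverse time from a rational point of $(s,s+\eps)$. Two independent Brownian motions are then at their running minima at the same positive time. By L\'evy's theorem, this has the same probability as a return of planar Brownian motion to the origin, which is zero.
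\end{proof}

\begin{proof}[Proof of Theorem \ref{thmLimit}]
By compactness and Skorokhod's theorem, every subsequence has a further subsequence along which we may assume that $(f/a_n,D_n)\to(X,\mathbf L)$ almost surely. We work along it. Rounding times to $G$ preserves patterns. Hence, if $s_n/n\to s$ and $t_n/n\to t$, then $M(s_n,t_n)/a_n\to\M(s,t)$, and every limit point of optimal patterns for $(s_n,t_n)$ is a minimizer on $[s,t]$.

It follows that $M(\lfloor sn\rfloor,\lfloor tn\rfloor)/a_n\to\M(s,t)$ uniformly. So $\m$ exists, and it is the vague limit of $a_n^{-1}\sum w_{ij}\delta_{(i/n,j/n)}$. Given the support, the variables $(1-q^2)w_{ij}$ have mean one and uniformly exponential tails. Bernstein's inequality and a union bound give
$$
\sup_{s\le t}\big|N_n(s,t)-(1-q^2)M(\lfloor sn\rfloor,\lfloor tn\rfloor)\big|=O_{\prob}(n^{1/4}\log n),
$$
as short chords contribute only $O(1)$ to $N_n$. Since $(1-q^2)a_n=(1+q)\sqrt{2qn}$, this identifies the limit of $N_n$.

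The set $\mathbf L$ contains $\mathbf B_k$. It has no $(k+1)$-crossing, because crossing is an open condition. The law of $(\m,\mathbf L)$ is invariant under rotations. It now suffices to show that every chord outside $\mathbf B_k$ crosses all members of some $k$-crossing of $\mathbf L$, since this gives both $\mathbf L=\mathbf B_k$ and maximality.

We first check that crossings survive in the limit. Fix a small $\eta>0$. Among the crossing pairs of chords of $D_n$ of length at least $\eta n$, let $n\delta_n$ be the least cyclic distance between an endpoint of one chord and an endpoint of the other. Define $\delta'_n$ in the same way, using only endpoints in $[\eta n/4,\eta n/2]$. An empty minimum is infinite. Suppose that $\liminf\delta'_n=0$. Along a subsequence there are then crossing chords with left ends $i_n<i'_n$ and right ends beyond $\eta n$, where $i_n/n$ and $i'_n/n$ have a common limit $s\in[\eta/4,\eta/2]$. By Lemma \ref{coding}(ii), the optimal patterns for $(i_n-1,\lfloor\eta n\rfloor)$ have $\tau^k_2<i'_n/n$. So some minimizer on $[s,\eta]$ has $\tau^k_2=s$. By Lemma \ref{brownian}(ii), we conclude that $\liminf\delta'_n>0$ almost surely. A union bound over $O(1/\eta)$ rotations now shows that $1/\delta_n$ is tight. In particular, almost surely, $\delta_n\not\to0$ for every small rational $\eta$.

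Now fix $0<s<u<u'<t<1$ and suppose that $\m([0,s]\times[u,t])=0$, that is, $\M(s,u)=\M(s,t)$. A minimizer on $[s,u]$ is then a minimizer on $[s,t]$. By Lemma \ref{brownian}(i), all minimizers on $[s,t]$ have $\tau^k_k\le u$. For large $n$, all optimal patterns for $(\lfloor sn\rfloor,\lfloor tn\rfloor)$ therefore have $\tau^k_k<\lfloor u'n\rfloor/n$. By Lemma \ref{coding}(ii), $D_n$ has a $k$-crossing with left ends in $(sn,u'n]$ and right ends in $(tn,n]$. These chords have length at least $\eta n$ if $\eta<\min(s,t-u')$. Passing to a subsequence along which they converge and $\delta_n$ is bounded below, we obtain a $k$-crossing of $\mathbf L$ in $[s,u']\times[t,1]$. Every chord in $(0,s)\times(u',t)$ crosses all of its members.

This conclusion holds almost surely for all rational $s,u,u',t$, and after every rational rotation. Each chord outside $\mathbf B_k$ is covered by one of these choices.
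\end{proof}

\section{Oscillating Tableaux}

We next construct the path of Lemma \ref{coding}. Replace each vertex $v$ by $W_v+1$ consecutive points: one for each unit of multiplicity going to a smaller vertex, then one isolated point, then one for each unit going to a larger vertex. Join the points by arcs so that arcs meeting a common vertex do not cross. We get a partial matching of $\{1,\dots,\ell\}$, where $\ell=n+\sum_vW_v$, in which two arcs cross exactly when their chords do.

For $0\le s\le t\le\ell$, list the arcs $(i,j)$ with $i\le s$ and $j>t$ by increasing $i$. Let $\nu(s,t)$ be the shape obtained by Robinson--Schensted row insertion of the numbers $-j$. Then $|\nu(s,t)|$ is the number of these arcs. By Schensted's theorem, the number of rows of $\nu(s,t)$ is the size of their largest crossing. We regard $\nu(s,t)$ as a vector in $\mathbb Z^k$, with standard basis $e_1,\dots,e_k$, and we set $e_0=0$.

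The sequence $\nu(i,i)$, $0\le i\le\ell$, is the \emph{oscillating tableau} of the matching. Let $\mu^v$ and $\lambda^v$ be its values at the isolated point and at the last point of the vertex $v$. We write $\mu\prec\lambda$ if $\lambda_1\ge\mu_1\ge\dots\ge\lambda_k\ge\mu_k\ge0$. The next result collects Fomin's local rules, the RSK correspondence for a staircase, and Greene's theorem.

\begin{prop}[Sections 2 and 4.1 of \cite{Kra}]\label{RSK}
\begin{enumerate}
\item Increasing $s$ by one adds some $e_p$ to $\nu(s,t)$, and increasing $t$ by one subtracts some $e_p$, where $0\le p\le k$. For $i<j$, the two steps from $\nu(i-1,j-1)$ to $\nu(i,j)$ through $\nu(i,j-1)$ determine the two steps through $\nu(i-1,j)$. The pair $(e_p,-e_p)$ with $p\ge1$ becomes $(-e_{p-1},e_{p-1})$, and any other pair of steps is interchanged.
\item The map $w\mapsto(\lambda,\mu)$ is a bijection from multidissections to sequences
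$$
\emptyset=\lambda^0\succ\mu^1\prec\lambda^1\succ\dots\succ\mu^n\prec\lambda^n=\emptyset
$$
of partitions with at most $k$ rows, and $W_v=|\lambda^{v-1}|+|\lambda^v|-2|\mu^v|$. The oscillating tableau goes from $\lambda^{v-1}$ to $\mu^v$ by shortening rows $1,\dots,k$ in turn, and then to $\lambda^v$ by lengthening rows $k,\dots,1$ in turn.
\item The sum $\lambda^v_1+\dots+\lambda^v_m$ is the largest total multiplicity of a union of $m$ non-crossing families of chords $ij$ with $i\le v<j$. The same holds for $\mu^v$, with $i<v<j$.
\end{enumerate}
\end{prop}

We let $f$ run through the oscillating tableau by linear interpolation, spending the time interval $[(v-1)/n,v/n]$ on the $W_v+1$ steps of the vertex $v$. We let $G$ be the set of endpoints of the steps.

\section{Variational Formulas}

This section proves the first two parts of Lemma \ref{coding}, by showing that the least cost is unchanged by the local rules. For a word $\omega$ in the letters $\pm e_p$, a selector is now a sequence $\sigma(1)\dom\sigma(2)\dom\cdots$, and its \emph{value} is $\sum_i\langle\sigma(i),\omega_i\rangle$.

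\begin{prop}\label{invariance}
Let $\alpha\dom\beta$. The minimum of $\langle\sigma,\omega\rangle+\langle\sigma',\omega'\rangle$ over $\alpha\dom\sigma\dom\sigma'\dom\beta$ does not change when the pair of steps $(\omega,\omega')$ is transformed as in Proposition \ref{RSK}(i).
\end{prop}

\begin{proof}
This is clear if one of the steps is zero.

Suppose that the steps are $e_p$ and $-e_r$, in either order, with $p\ne r$. It is enough to show that the minimum is attained with $\sigma=\sigma'$. Given $\sigma\dom\sigma'$, the vector $\sigma-\sigma'$ has non-negative partial sums, so we can pair each of its entries $-1$ with a different earlier entry $+1$. Let $A$ be a set of coordinates that separates no pair. The vector equal to $\sigma$ on $A$ and to $\sigma'$ off $A$ then lies between $\sigma$ and $\sigma'$. If $p$ and $r$ are not paired with each other, $A$ can contain either of them without the other, so one such vector, used for both steps, gives the same value as $(\sigma,\sigma')$. If they are paired, then one of $\sigma,\sigma'$, used for both steps, gives $-1$, which is the least possible value.

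Finally, consider $(e_p,-e_p)\mapsto(-e_{p-1},e_{p-1})$. Let $g_m\ge0$ be the $m$th partial sum of $\sigma-\sigma'$, with $g_0=g_{-1}=0$. The two values are $g_p-g_{p-1}$ and $g_{p-2}-g_{p-1}$. Both are at least $-1$, and both vanish when $\sigma=\sigma'$. If $\alpha$ and $\beta$ have the same $(p-1)$th partial sum, then $g_{p-1}=0$ and both minima are $0$. Otherwise, join $\alpha$ to $\beta$ by a chain in which each step lowers a single partial sum by one. (To find the next step, take the first coordinate where the current vector differs from $\beta$, and lower the partial sum at the end of that run of ones.) Some step of this chain has $g_{p-1}=1$ and all other $g_m=0$. So both minima are $-1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{coding}(i) and (ii)]
We prove the statements for the matching, indexing $G$ by $0,\dots,\ell$.

(i) Zero steps do not affect the least value. So we may take $\omega$ to be the word of steps along
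$$
\nu(s,s),\ \nu(s,s+1),\ \nu(s+1,s+1),\ \nu(s+1,s+2),\ \dots,\ \nu(t,t).
$$
The local rules for $s<i<j\le t$ turn it into the word along $\nu(s,s)\searrow\nu(s,t)\nearrow\nu(t,t)$. Here $\searrow$ means that the second argument increases and $\nearrow$ that the first does. By Proposition \ref{invariance}, the least value is unchanged. For the new word it is best to use $(1,\dots,1)$ on the descent and $0$ on the ascent. The least value is thus $|\nu(s,t)|-|\nu(s,s)|$, and \eqref{selectorCost} gives (i).

(ii) Insert a zero letter at time $u$. The condition $\tau^k_r\ge u$ amounts to requiring that the selector has fewer than $r$ zeros at this letter. We compute the least value under this constraint. Applying local rules on each side of the inserted letter, we reach the word along
$$
\nu(s,s)\searrow\nu(s,u)\nearrow\nu(u,u)\searrow\nu(u,t)\nearrow\nu(t,t).
$$
As before, we use $(1,\dots,1)$ on the first part and $0$ on the last. On the second part the selector automatically has fewer than $r$ zeros. On the third part we may change all but its first $r-1$ zeros to ones, which preserves the order $\dom$ and does not increase the value. So we may impose the constraint at every letter of the two middle parts. It then reads $\sigma(i)\dom(0^{r-1}1^{k-r+1})$ for all $i$, so Proposition \ref{invariance} applies to these two parts together. They become $\nu(s,u)\searrow\nu(s,t)\nearrow\nu(u,t)$.

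It follows that the constrained minimum exceeds the free minimum by the least value, on the ascent $\nu(s,t)\nearrow\nu(u,t)$, of a selector that always has fewer than $r$ zeros. Let $e_{p_1},e_{p_2},\dots$ be the nonzero steps of this ascent. We claim that the excess vanishes if and only if $(p_i)$ has no strictly increasing subsequence of length $r$.

If the excess vanishes, each $p_i$ is the position of a zero of $\sigma(i)$. The position of the $m$th zero is non-increasing in $i$, so $(p_i)$ is a union of $r-1$ non-increasing subsequences. Conversely, place the $m$th zero of $\sigma(i)$ at the least possible last term of a strictly increasing subsequence of $p_1,\dots,p_i$ of length $m$, whenever there is one. This defines a selector of value zero, and proves the claim.

The ascent describes the part with entries in $(s,u]$ of the recording tableau of the arcs that end after $t$. The $i$th smallest entry of this skew tableau is in row $p_i$. Strictly increasing subsequences of $(p_i)$ thus correspond to decreasing subsequences of its row reading word, and their greatest length is the number of rows of its rectification. This rectification is the recording tableau of the arcs that start in $(s,u]$ and end after $t$ \cite[Section 5.1, Proposition 1]{Ful}. Its number of rows is the size of their largest crossing, which proves (ii).
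\end{proof}

\section{Asymptotic Estimates}

We now prove Lemma \ref{coding}(iii), using the classical determinantal method for non-intersecting walks. Define
$$
T_q(\lambda,\lambda')=(1-q)^{2k}\sum_{\mu\prec\lambda,\ \mu\prec\lambda'}q^{|\lambda|+|\lambda'|-2|\mu|}.
$$
By Proposition \ref{RSK}(ii), the sequence $(\lambda^v)$ has probability $\prod_vT_q(\lambda^{v-1},\lambda^v)/T^n_q(\emptyset,\emptyset)$. Put $\rho=(k,\dots,1)$ and
$$
\phi_q(\theta)=\frac{(1-q)^2}{|1-qe^{i\theta}|^2}=\frac1{1+\kappa^2(1-\cos\theta)},\qquad
\Phi_q=\prod_{j=1}^k\phi_q(\theta_j),\qquad S_\lambda=\det\big[\sin((\lambda_i+\rho_i)\theta_j)\big].
$$

\begin{prop}\label{integral}
For $q_1,\dots,q_m\in(0,1)$,
$$
T_{q_1}\cdots T_{q_m}(\lambda,\lambda')=\frac{(2/\pi)^k}{k!}\int_{[0,\pi]^k}S_\lambda S_{\lambda'}\,\Phi_{q_1}\cdots\Phi_{q_m}\,d\theta.
$$
\end{prop}

\begin{proof}
We have $\mathbf 1(\mu\prec\lambda)=\det[\mathbf 1(\mu_i+\rho_i\le\lambda_j+\rho_j)]$. The Cauchy--Binet formula therefore gives $T_q(\lambda,\lambda')=\det[K_q(\lambda_i+\rho_i,\lambda'_j+\rho_j)]$, where
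$$
K_q(x,x')=(1-q)^2\sum_{y=1}^{\min(x,x')}q^{x+x'-2y}=\frac{1-q}{1+q}\big(q^{|x-x'|}-q^{x+x'}\big)=\frac2\pi\int_0^\pi\sin(x\theta)\sin(x'\theta)\phi_q(\theta)\,d\theta.
$$
Composing these kernels multiplies the functions $\phi_q$. The result follows from the Cauchy--Binet formula and its integral version.
\end{proof}

For real $m\ge0$, let $I(m)=\frac{(2/\pi)^k}{k!}\int S_\emptyset^2\Phi_q^m\,d\theta$. This decreases in $m$, and equals $T^m_q(\emptyset,\emptyset)$ for integer $m$.

\begin{prop}\label{local}
Suppose that $m/n\to s>0$, $\lambda/a_n\to x$ and $\lambda'/a_n\to x'$. There are constants $c_s>0$ and $c'_s$ such that
$$
a_n^{2k^2+k}I(m)\to c_s,\qquad a_n^{k^2+k}T^m_q(\emptyset,\lambda)\to c'_sH_s(x),\qquad a_n^kT^m_q(\lambda,\lambda')\to P_s(x,x'),
$$
where $P_s$ is the transition density of Brownian motion killed on leaving $\mathbb W$.
\end{prop}

\begin{proof}
Substitute $\theta=\xi/a_n$. Then $\Phi_q^m\to e^{-s\|\xi\|^2/2}$. Also $\Phi_q^m\le\prod_j(1+2\xi_j^2/\pi^2n)^{-m}$, which for any $A$ is $O((1+\|\xi\|)^{-A})$, uniformly in large $n$. From
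$$
S_\emptyset=\pm\prod_j\sin\theta_j\prod_{i<j}2(\cos\theta_i-\cos\theta_j)
$$
we see that $a_n^{k^2}S_\emptyset$ tends to $\pm h(\xi)$ and is bounded by $|h(\xi)|$. So dominated convergence applies to all three integrals. The second limit is $e^{-\|x\|^2/2s}$ times a polynomial of degree at most $k^2$. This polynomial is antisymmetric and odd in each variable, so it is a multiple of $h$. The third limit is $\det[g_s(x_i-x'_j)-g_s(x_i+x'_j)]$, with $g_s$ the Gaussian density of variance $s$. This is $P_s(x,x')$, by the reflection principle.
\end{proof}

\begin{prop}\label{moment}
For $1\le m\le n$, we have $\E|\lambda^m|^4\le C\kappa^4m^2$.
\end{prop}

\begin{proof}
By symmetry, we may assume that $m\le n/2$. The function $S_\lambda/S_\emptyset$ is a character of the compact symplectic group, so it is bounded in modulus by its value $d_\lambda$ at $0$. Hence
$$
\prob(\lambda^m=\lambda)\le T^m_q(\emptyset,\lambda)\,d_\lambda\,\frac{I(n-m)}{I(n)}\le C\,T^m_q(\emptyset,\lambda)\,d_\lambda.
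$$
Proposition \ref{integral} gives the sine expansion $S_\emptyset\Phi_q^m=\sum_\lambda T^m_q(\emptyset,\lambda)S_\lambda$. Applying the Laplacian twice,
$$
\sum_\lambda T^m_q(\emptyset,\lambda)\,d_\lambda\|\lambda+\rho\|^4=\lim_{\theta\to0}\frac{\nabla^4(S_\emptyset\Phi_q^m)}{S_\emptyset}.
$$
The limit is the ratio of the Taylor terms of degree $k^2$. It is therefore a linear combination, with coefficients depending only on $k$, of derivatives of $\Phi_q^m$ at $0$ of order at most four. These are $O(\kappa^4m^2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{coding}(iii)]
Let $u<v$. By Proposition \ref{RSK}(i), the shapes $\lambda^u$ and $\lambda^v$ contain a common shape of size $M(u,v)$. So $\|\lambda^v-\lambda^u\|_1$ is at most $M(u,u)+M(v,v)-2M(u,v)$, the total multiplicity of the chords with exactly one end in $(u,v]$. By rotation invariance, this total has the law of $|\lambda^{v-u}|$. Proposition \ref{moment} and Kolmogorov's criterion show that the linear interpolation of $v/n\mapsto\lambda^v/a_n$ is tight. The case $m=1$ gives $\max_vW_v/a_n\to0$ in probability, so $f/a_n$ has the same limit points. The limits in Proposition \ref{local} are locally uniform, and with tightness they show that the finite-dimensional laws of any limit point are those given by \eqref{weight}.
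\end{proof}

\section{Vertex Degrees}

We turn to Theorem \ref{thmDegree}. We first bound the degrees of one and two vertices, and then compare with a model that has independent steps. Write $R_v=\deg v-2k$ for the number of chords at $v$ that are not short.

\begin{prop}\label{degreeBounds}
For $j\ge0$,
\begin{equation}\label{oneVertex}
\prob(R_v=j)\le\prob(Y=j)\,\frac{I(n-1-j/2)}{I(n)}\qquad(j\le n).
\end{equation}
For $u\ne v$ and $j\ge2$, we have $\prob(R_u\ge j,\,R_v\ge j)\le Cj^{4k}b^{-2j}$.
\end{prop}

\begin{proof}
For $0<y<b$, let $\tilde q=yq/(1-q^2+yq^2)<1$, so that $\tilde qq/(1-\tilde qq)=yz$. Using $\tilde q$ instead of $q$ at the vertex $v$ multiplies the weight of each chord at $v$ by $y$. If $d_v$ is the degree of $v$ in the support of $w$, we thus have
\begin{equation}\label{tilt}
\E\big[(\tilde q/q)^{W_v}\,\big|\,\text{support}\big]=y^{d_v},\qquad \E y^{d_v}=(1-q^2+yq^2)^{2k}\,\E y^{R_v}.
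\end{equation}
By Proposition \ref{integral}, $\E y^{R_v}$ is then the average, for the density proportional to $S_\emptyset^2\Phi_q^n$, of
$$
\prod_{\zeta}\frac{1-q\zeta}{1-q^2-yq(\zeta-q)},\qquad\zeta\in\{e^{\pm i\theta_1},\dots,e^{\pm i\theta_k}\}.
$$
For $\zeta=e^{i\theta}$, the coefficient of $y^m$ in one factor has modulus $(1+q)^{-1}b^{-m}\phi_q(\theta)^{-(m+1)/2}$. The coefficient of $y^j$ in the product is therefore at most $\prob(Y=j)\Phi_q^{-1-j/2}$ in modulus. This gives \eqref{oneVertex}.

Now use $\tilde q$ at both $u$ and $v$, with $y=b(1-1/j)\ge1$. The chord $uv$ gets the weight $\tilde q^2/(1-\tilde q^2)=zy^2/(1-q^2(y-1)^2)\ge zy^2$. Since $\Phi_{\tilde q}\le1$,
$$
\E y^{R_u+R_v}\le\Big(\frac{1-q}{1-\tilde q}\Big)^{4k}\frac{I(n-2)}{I(n)},\qquad\text{where}\quad\frac{1-q}{1-\tilde q}=\frac{1-q^2+yq^2}{q(b-y)}\le Cj.
$$
Markov's inequality completes the proof.
\end{proof}

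Let $\gamma_v=(\lambda^{v-1}-\mu^v,\lambda^v-\mu^v)$, which determines the steps of the vertex $v$. By Lemma \ref{coding}(i) and \eqref{selectorCost}, $M(u,v)-|\lambda^u|$ is a fixed function of $\gamma_{u+1},\dots,\gamma_v$. Hence
\begin{equation}\label{inverse}
w_{uv}=M(u,v-1)-M(u-1,v-1)-M(u,v)+M(u-1,v)
\end{equation}
is a fixed function of $\gamma_u,\dots,\gamma_v$. For $L<v\le n-L$, the number $R^L_v$ of chords at $v$ with length in $(k,L]$ is thus a function of $\gamma_{v-L},\dots,\gamma_{v+L}$. Similarly, the event $A_v=\{M(v,v+L)\ne M(v-1,v+L)\}$ that $v$ has a neighbor beyond $v+L$ depends only on $\gamma_v,\dots,\gamma_{v+L}$.

Let $\Q$ be the law under which all coordinates of the $\gamma_v$, $v\in\mathbb Z$, are independent and take the value $m\ge0$ with probability $(1-q)q^m$. We define $R^L_v$ and $A_v$ under $\Q$ by the same functions. The walk formed by the steps has variance $\kappa^2$ per vertex in each coordinate, so after rescaling it converges under $\Q$ to Brownian motion.

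\begin{prop}\label{compare}
Fix $\eps\in(0,\frac12)$ and let $m=\lfloor\eps n\rfloor$. Let $E_n$ be events depending on $\gamma_{m+1},\dots,\gamma_{n-m}$. Suppose that $\Q(E_n)\to p$, and that under $\Q$ the event $E_n$ is asymptotically independent of the rescaled walk. Then $\prob(E_n)\to p$.
\end{prop}

\begin{proof}
With respect to the product of counting measure and $\Q$, the density of $(\lambda^m,\gamma_{m+1},\dots,\gamma_{n-m})$ is $T^m_q(\emptyset,\lambda^m)T^m_q(\lambda^{n-m},\emptyset)/I(n)$ on the event that the shapes interlace. They do so for large $n$ whenever the rescaled path converges to a path in $\mathbb W$. Proposition \ref{local}, \eqref{weight} and Fatou's lemma give $\liminf\prob(E_n)\ge p$. The same argument applies to the complement of $E_n$.
\end{proof}

\begin{prop}\label{free}
Let $j\ge2$ and $L=l^k$, where $l\ge2$ is an integer. Then
$$
0\le\prob(Y\ge j)-\Q(R^L_0\ge j)\le Cj^{2k+1}b^{-j}l^{-1/2},
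$$
and $\Q(R^L_u\ge j,\,R^L_v\ge j)\le Cj^{4k}b^{-2j}$ for $u\ne v$.
\end{prop}

\begin{proof}
Fix $q$, $j$ and $L$, and let $v$ be the middle vertex of a polygon of odd size tending to infinity. By Proposition \ref{compare}, the steps near $v$ converge in law to $\Q$. The second assertion therefore follows from Proposition \ref{degreeBounds}. The ratio in \eqref{oneVertex} is bounded and tends to $1$. So $R_v\to Y$ in law, which gives the lower bound, and $\E y^{R_v}\to\E y^Y=(1+q-yq)^{-2k}$ for $y<b$.

By reflection, the difference to be bounded is at most $2\limsup\prob(R_v\ge j,\,A_v)$. Take $y=b(1-1/j)$. By \eqref{tilt},
$$
\prob(R_v\ge j,\,A_v)\le y^{-j}\,\E\big[(\tilde q/q)^{W_v};A_v\big].
$$
The mean of $(\tilde q/q)^{W_v}$ converges to $((1-q)/(1-\tilde q))^{2k}$, which is its mean under $\Q$. So these variables are uniformly integrable, and the limit of the right side is at most $Cj^{2k}b^{-j}\widetilde\Q(A_0)$. Here $\widetilde\Q$ is $\Q$ with the parameter $\tilde q$ at the vertex $0$. It remains to show that $\widetilde\Q(A_0)\le Cjl^{-1/2}$.

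Take a selector of least value on the steps of the vertices $0,\dots,L$. On $A_0$ it is not identically $(1,\dots,1)$ on the steps of the vertex $0$. So it has a zero at one of these steps and at all later steps. Let $p(i)$ be the position of its first zero at step $i$, which is non-increasing in $i$. Changing this zero to a one up to any given step produces another selector. Hence all partial sums of $\sum_i\langle e_{p(i)},\omega_i\rangle$ are non-negative.

Since $p(i)$ changes at most $k-1$ times, it is constant on the vertices in $(l^{r-1},l^r]$ for some $1\le r\le k$. The earlier steps contribute at most $U_r=W_0+2kO_r$, where $O_r$ is the largest modulus of a coordinate of a partial sum of the steps of the vertices $1,\dots,l^{r-1}$. So, over the next $m=l^r-l^{r-1}$ vertices, some coordinate of the walk never falls more than $U_r$ below its initial value.

These later steps are independent of $U_r$. For a given coordinate, with $x=U_r+1$, the conditional probability is $\sum_{x'}K^m_q(x,x')$. This is the mass of $(-x,x]$ for the law with characteristic function $\phi_q^m$, so it is at most $\frac{2x}\pi\int_0^\pi\phi_q^m\le Cx/(\kappa\sqrt m)$. By Doob's inequality, the mean of $U_r+1$ is at most $C\kappa(j+l^{(r-1)/2})$. Summing over $r$ and the coordinates gives the required bound.
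\end{proof}

\begin{proof}[Proof of Theorem \ref{thmDegree}]
Consecutive tails of $Y$ have bounded ratios. By monotonicity in $j$, it is therefore enough to consider subsequences along which $n\prob(Y\ge j)\to\beta\in(0,\infty)$. Then $j=O(\log n)$ and $b^{-j}=O(1/n)$. Let $Z$ count the vertices with $R_v\ge j$. The ratio in \eqref{oneVertex} is bounded, and tends to $1$ uniformly for degrees up to $\sqrt n$. Hence $\limsup\E Z\le\beta$.

Fix $\eps$, and let $l=\lfloor n^{1/4k}\rfloor$ and $L=l^k$. Divide the vertices between $\eps n$ and $(1-\eps)n$ into blocks of length $\lfloor\sqrt n\rfloor$, discarding a remainder. Call a block \emph{marked} if $R^L_v\ge j$ for some vertex $v$ of the block at distance more than $L$ from its ends. Let $Z'\le Z$ be the number of marked blocks.

Under $\Q$ the blocks are independent. By Proposition \ref{free} and the Bonferroni inequalities, each is marked with probability $(\beta+o(1))n^{-1/2}$. So $Z'$ converges to a Poisson variable of mean $(1-2\eps)\beta$. Now resample the marked blocks conditionally on being unmarked. The new walk is independent of $Z'$. It differs from the old one by $o(a_n)$ in probability, since $Z'$ is tight and no block involved moves the walk by more than $o(a_n)$. Proposition \ref{compare} therefore shows that $Z'$ has the same Poisson limit under $\prob$.

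By Fatou's lemma, $\limsup\prob(Z\ne Z')\le\limsup\E(Z-Z')\le2\eps\beta$. Letting $\eps\to0$, we obtain $\prob(Z=0)\to e^{-\beta}$.
\end{proof}

\section{Flips}

Finally, we let $k$ be arbitrary and use the variational formula to compare the flip graph with a convex polytope. Let $N=k(2n-2k-1)$. For a $k$-triangulation $d$, let $\Sigma_d$ be the $N$-dimensional simplex of real arrays $w\ge0$ supported on $d$ with $\sum w_{ij}\le1$. Let $\Sigma=\bigcup_d\Sigma_d$. Let $\mathcal K$ be the convex polytope of real interlacing sequences as in Proposition \ref{RSK}(ii) with $\sum_v(|\lambda^v|-|\mu^v|)\le1$. Its coordinates lie in $[0,1]$.

\begin{prop}\label{polytope}
There is a homeomorphism $\Psi:\Sigma\to\mathcal K$ that preserves normalized volume and satisfies $\|w-w'\|_\infty\le4k^2\|\Psi(w)-\Psi(w')\|_\infty$.
\end{prop}

\begin{proof}
Define $\Psi$ by the formulas of Proposition \ref{RSK}(iii), which are continuous and homogeneous in $w$. By Proposition \ref{RSK}(ii), for each positive integer $R$ it is a bijection between the points of $\Sigma$ and of $\mathcal K$ with coordinates in $R^{-1}\mathbb Z$. Letting $R\to\infty$ shows that $\Psi$ is onto and preserves normalized volume.

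For integer $w$, the steps of a vertex form $2k$ runs of equal letters, possibly empty, in a fixed order. An optimal selector can be taken constant on each run. At the ends of the runs, each coordinate of $f$ is a prescribed coordinate of $\Psi(w)$. By Lemma \ref{coding}(i), $M(u,v)$ is therefore the minimum of a fixed family of linear forms in $\Psi(w)$, each a signed sum of $k^2$ coordinates. Now \eqref{inverse} gives the inequality for integer arrays. It extends to $\Sigma$ by homogeneity and continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmFlips}]
We use the isoperimetric inequality of \cite{DF}. If a convex body has diameter at most $1$ in some norm, and two measurable subsets are at distance at least $\eps$, then the rest of the body has volume at least $\eps$ times the smaller of their volumes.

Give each simplex volume one, and let $|\partial\mathcal S|$ be the number of edges leaving $\mathcal S$. Let $V_2=\bigcup_{d'\notin\mathcal S}\Sigma_{d'}$, and let $V_1$ be the set of points of $\Sigma$ at sup-distance more than $\delta$ from $V_2$. A point of $\Sigma_d$ within $\delta$ of $\Sigma_{d'}$ has all its coordinates in $d\setminus d'$ at most $\delta$. Such points have volume at most $N\delta$ if $d$ and $d'$ are adjacent, and $O(\delta^2)$ if they differ in more than one chord. Applying the inequality to $\Psi(V_1)$ and $\Psi(V_2)$ gives
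$$
N\delta\,|\partial\mathcal S|+O(\delta^2)\ge\frac\delta{4k^2}\big(|\mathcal S|-O(\delta)\big).
$$
Letting $\delta\to0$ and using $N\le2kn$ proves the first assertion. The lazy walk thus has conductance at least $1/(16k^4n^2)$. It has at most $2^{n^2}$ states, so Cheeger's inequality gives the bound on the mixing time.
\end{proof}

\end{document}
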